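# Prym varieties from a single quadrisecant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Prym analogue of Welters' trisecant conjecture. Let $(A,\Theta)$ be a simple principally polarized abelian variety of dimension $g\ge 6$ with $\dim\operatorname{Sing}\Theta\le g-5$. Suppose that its Kummer variety has one quadrisecant plane, and that the four points are not all $4$-torsion. Then $(A,\Theta)$ is a Prym variety, and the quadrisecant is the one given by Fay's Pfaffian identity. The main new step uses the triality of $D_4$ to produce a second quadrisecant from the first.

## 1. Introduction

Let $(A,\Theta)$ be a complex principally polarized abelian variety (ppav). Write $A=V/\Lambda$ with $V=\mathbb C^g$ and $\Lambda=\mathbb Z^g+\tau\mathbb Z^g$, and let $\theta$ be the Riemann theta function. A *quadrisecant* is a quadruple $a_1,\dots,a_4\in V$, with $a_i\pm a_j\notin\Lambda$ for $i\neq j$, such that

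$$\sum_{i=1}^4 c_i\,\theta(z+a_i)\,\theta(z-a_i)=0\qquad\text{for all }z\in V,\tag{1}$$

with constants $c_i$ not all zero. By the addition formula, this says that four distinct points of the Kummer variety lie in a plane.

A *Beauville pair* $(X,\sigma)$ is an irreducible nodal curve with an involution whose fixed points are exactly the nodes, and which does not exchange the branches at any node. If $X$ is smooth, this is an étale double cover. The Prym variety $P=\ker(1+\sigma)^0\subset\operatorname{Pic}^0X$ is an abelian variety. It has a principal polarization whose double is the pullback of the polarization on the Jacobian of the normalization $C$ of $X$. It lies in the closure $\overline{\mathcal P}_g\subset\mathcal A_g$ of the locus of Pryms of étale covers [Mu, Be].

The Abel–Prym map $u:C\to P$ is given by $u(x)-u(y)=[x-\sigma x-y+\sigma y]$, normalized so that $u\circ\sigma=-u$. If $p_1,\dots,p_4\in V$ lie over $u(C)$, then an identity (1) holds with

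$$\begin{aligned}a_1&=\tfrac12(p_1+p_2+p_3+p_4),&a_2&=\tfrac12(p_1+p_2-p_3-p_4),\\ a_3&=\tfrac12(p_1-p_2+p_3-p_4),&a_4&=\tfrac12(p_1-p_2-p_3+p_4).\end{aligned}\tag{2}$$

This is due to Fay [Fa] and Beauville–Debarre [BD2] for smooth $X$, and follows by specialization for nodal $X$. We call these the *Fay quadrisecants*.

Borot and Buc-d'Alché [BB] derived identities of the form (1) from Pfaffian formulae for random matrices. Their period matrices are twice or half that of a hyperelliptic curve. They asked whether new identities for other abelian varieties can arise in this way. Their identities are Fay quadrisecants of the Beauville pairs obtained by gluing the Weierstrass points in pairs. The underlying question is which ppavs satisfy an identity (1) at all.

### Previous results

For three terms, Krichever [Kr] proved Welters' conjecture that one trisecant characterizes Jacobians among indecomposable ppavs. For four terms, the following was known.

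* Beauville and Debarre [BD2] proved that $\overline{\mathcal P}_g$ is one irreducible component of the locus of ppavs with a quadrisecant. They also found ppavs with a quadrisecant that are not Pryms.
* Debarre [De] characterized Pryms, under additional hypotheses, by a one-parameter family of quadrisecants.
* Grushevsky and Krichever [GK] gave a characterization by a *symmetric pair* of quadrisecants: (2) together with the quadruple obtained by replacing $p_4$ with $-p_4$.
* Aburto [Ab] constructed a family of quadrisecants from one degenerate and one ordinary quadrisecant, under a reducedness hypothesis.

To my knowledge there was no characterization by a single quadrisecant; see the survey [Gr].

### New results

**Theorem.** *Let $(A,\Theta)$ be a simple ppav of dimension $g\ge6$ whose theta divisor is locally factorial. Let $a_1,\dots,a_4$ be a quadrisecant with $4a_i\notin\Lambda$ for some $i$. Then $(A,\Theta)$ is the Prym variety of a Beauville pair. After possibly replacing $a_4$ by $-a_4$, the given quadrisecant is a Fay quadrisecant of that pair.*

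A hypersurface that is regular in codimension three is locally factorial [SGA2, XI.3.14]. So the hypothesis on $\Theta$ holds whenever $\dim\operatorname{Sing}\Theta\le g-5$, that is, outside the Andreotti–Mayer locus.

**Corollary 1.** *A simple ppav of dimension $g\geq 6$ with $\dim\operatorname{Sing}\Theta\le g-5$ lies in $\overline{\mathcal P}_g$ if and only if it has a quadrisecant not contained in $A[4]$.*

**Corollary 2.** *Every simple ppav of dimension $g\ge6$ with a quadrisecant not contained in $A[4]$ satisfies $\dim\operatorname{Sing}\Theta\ge g-6$.*

For $g\le5$ one has $\overline{\mathcal P}_g=\mathcal A_g$. For $g\ge6$ a very general Prym is simple. The Prym of an étale cover satisfies $\dim\operatorname{Sing}\Theta\le g-5$ unless the base curve is hyperelliptic, trigonal or bielliptic [Mu, §7].

Some hypothesis on $A$ is necessary. Suppose that $A$ contains an elliptic curve $E$ with $\Theta\cdot E=2$. The even sections of $\mathcal O(2\Theta)|_E$ form a three-dimensional space, so the Kummer image of $E$ lies in a plane. These ppavs depend on $1+g(g-1)/2$ parameters, which exceeds $\dim\overline{\mathcal P}_g=3g$ for $g\ge7$. Symmetric pairs also occur on $E$, so the statement of [GK] must likewise be read with a nondegeneracy hypothesis. I do not know whether the factoriality and torsion hypotheses of the Theorem can be removed.

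The proof does not use the theorems of [De], [GK] or [Kr], but it borrows several ideas. Factoriality is used to control intersections of theta divisors as in [BD1]. Secants are deformed order by order as in [AD]. The cubic expressions of Section 3 appear in Krichever's trisecant criterion. The route through a curve of twice the minimal class follows [De] and [We], and the residue pairing of Section 6 is familiar from the BKP hierarchy [Sh].

In Sections 2–6 we assume the hypotheses of the Theorem.

## 2. Divisors on the theta divisor

Let $\widetilde\Theta\subset V$ be the zero set of $\theta$. It is normal, and it is connected by the Lefschetz theorem. Let $\mathbb F$ be its field of meromorphic functions.

Put $\Theta_w=\Theta-w$ and $H(w)=H^0(\Theta,\mathcal O(\Theta_w))$. We regard $H(w)$ as the space of holomorphic functions on $\widetilde\Theta$ with the automorphy factors of $\theta(z+w)$. The restriction sequence from $A$ to $\Theta$ gives three standard facts:

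* $H(w)=\mathbb C\,\theta(z+w)$ if $w\notin\Lambda$.
* The map $U\mapsto\partial_U\theta$ is an isomorphism $V\to H(0)$.
* Every section of $\mathcal O_\Theta(2\Theta)$ extends to $A$, and so is an even function.

By the Grothendieck–Lefschetz theorem [SGA2, XII], $\operatorname{Pic}A\to\operatorname{Pic}\Theta$ is an isomorphism. Since $\Theta$ is locally factorial, every Weil divisor on $\Theta$ has a class in $\operatorname{Pic}A$. For $w\notin\Lambda$, let $Y_w$ be the divisor of $\theta(z+w)$ on $\Theta$. Then $Y_w=Y_{w'}$ only if $w-w'\in\Lambda$.

To $L\in\operatorname{Pic}A$ attach the endomorphism $f=\phi_\Theta^{-1}\phi_L$. Its eigenvalues $f_1\le\dots\le f_g$ on $V$ are those of the Hermitian form $c_1(L)$ relative to $c_1(\Theta)$. They are the roots of the monic integer polynomial $\chi(t\Theta-L)$.

**Lemma 1.** *Suppose that $L$ and $L'$ have nonzero sections on $\Theta$, and that $L\otimes L'$ is numerically equivalent to $3\Theta$. Then $f\in\{0,1,2,3\}$ or $f^2-3f+1=0$.*

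*Proof.* Either $H^0(A,L)\ne0$ or $H^1(A,L(-\Theta))\neq0$. A line bundle whose Hermitian form has $s$ negative eigenvalues has no cohomology in degrees below $s$ [BL, §3.4]. Hence $f_1\ge0$ or $f_2\ge1$.

Choose coordinates diagonalizing both forms. Integrating $\prod_{j\ge3}i\,dz_j\wedge d\bar z_j$ over an effective divisor of $L|_\Theta$ gives $f_1+f_2\ge0$. The same arguments for $L'$ show that $f_g\le3$ or $f_{g-1}\le2$, and that $f_{g-1}+f_g\le6$.

If $f$ is an integer, we are done, so suppose it is not. As $A$ is simple, every nonzero endomorphism is an isogeny. So no $f_i$ is an integer, and any $Q\in\mathbb Z[t]$ with $\prod|Q(f_i)|<1$ satisfies $Q(f)=0$.

Suppose that all $f_i$ lie in $(0,3)$. Take $Q=y(y-1)(y-2)$ with $y=t(3-t)$. Since $|Q|<1$ on $[0,3]$, we get $Q(f)=0$. The factors $y$ and $y-2$ have integer roots, so $f^2-3f+1=0$.

Otherwise, exchanging $L$ and $L'$ if necessary, we have $f_1<0$ and $f_2>1$. There are three cases.

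* If $f_g>3$, then $f_2,\dots,f_{g-1}\in(1,2)$, $f_1>-2$ and $f_g<5$. For $Q=(t-1)(t-2)$ the product is less than $12^2\cdot4^{2-g}$.
* If $f_g<3$ and $f_2>2$, then $f_1>-3$. For $Q=(t-2)(t-3)$ the product is less than $30\cdot4^{1-g}$.
* If $f_g<3$ and $f_2<2$, then $f_1>-2$. For $Q=(t-1)(t-2)(t-3)$ the product is less than $60\,(2/5)^{g-1}$.

Each bound is below $1$ for $g\ge6$. This forces $f$ to be an integer, a contradiction. ∎

**Lemma 2.**

(a) *For every $w$, the divisor of a nonzero element of $H(w)$ is prime.*

(b) *Suppose that $L\otimes L'\cong\mathcal O(3\Theta)$ and that both $h^0(\Theta,L)$ and $h^0(\Theta,L')$ are at least $2$. Then $\{L,L'\}=\{\mathcal O(\Theta),\mathcal O(2\Theta)\}$.*

*Proof.* If $f^2-3f+1=0$, each of the eigenvalues $(3\pm\sqrt5)/2$ has multiplicity $g/2$.

(a) Suppose that the divisor is $D_1+D_2$ with both summands effective and nonzero. Let $f$ be attached to $D_1$. Taking degrees gives $0<\sum f_i<g$. Lemma 1, applied to $D_1$ and $D_2+2\Theta|_\Theta$, gives $\sum f_i\in\{0,g,3g/2,2g,3g\}$. This is a contradiction.

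(b) If $f^2-3f+1=0$, then $h^0(A,L)=\prod f_i=1$ and $H^1(A,L(-\Theta))=0$, so $h^0(\Theta,L)=1$. A numerically trivial bundle has at most one independent section. So we may assume $f=1$. Then $L=\mathcal O(\Theta_w)$, and $\dim H(w)\ge2$ forces $w\in\Lambda$. ∎

## 3. Triality produces a second quadrisecant

Let $e_1,\dots,e_4$ be the standard basis of $\mathbb R^4$. The *roots* are the 24 vectors $\pm e_i\pm e_j$ with $i\ne j$. There are three *frames*: the set $\mathcal V=\{\pm e_i\}$, and the sets $\mathcal S^+$ and $\mathcal S^-$ of vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an even and an odd number of minus signs. Each frame is an orthonormal basis together with its negative. In each frame, the sums of two orthogonal elements are exactly the roots.

Let $a:\mathbb R^4\to V$ be the linear map with $a(e_i)=a_i$. By hypothesis $a(\alpha)\notin\Lambda$ for every root $\alpha$. Put $\theta_\alpha=\theta(z+a(\alpha))\in\mathbb F^\times$. Comparing prime divisors gives the following fact.

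(∗) *If $b,b',b''$ are mutually orthogonal in one frame, then $\theta_{b+b'}\theta_{b-b'}$ and $\theta_{b+b''}\theta_{b-b''}$ are linearly independent over $\mathbb C$.*

Replace $z$ by $z\pm a_i$ in (1) and restrict to $\widetilde\Theta$. We obtain

$$\sum_{j\neq i}c_j\,\theta_{\pm e_i+e_j}\theta_{\pm e_i-e_j}=0 .$$

By (∗), either all or none of the three coefficients in each such relation vanish. Hence all $c_i$ are nonzero. Choose square roots and set $t(\alpha)=\sqrt{c_i}\sqrt{c_j}\,\theta_\alpha$ for $\alpha=\pm e_i\pm e_j$.

For a frame $\mathcal S$, consider the following linear system for a function $d:\mathcal S/\{\pm1\}\to\mathbb F$:

$$\sum_{b'\in\mathcal S/\{\pm1\},\ b'\perp b}d(b')\,t(b+b')\,t(b-b')=0\qquad\text{for all }b\in\mathcal S.\tag{$E_{\mathcal S}$}$$

We have shown that $d=1$ solves $(E_{\mathcal V})$.

**Proposition 3.** *One of $(E_{\mathcal S^+})$ and $(E_{\mathcal S^-})$ has a solution with values in $\mathbb C^\times$.*

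*Proof.* For $b\in\mathcal S^+$ and $b'\in\mathcal S^-$, the roots orthogonal to both form a hexagon $\pm\{\alpha,\beta,\gamma\}$ with $\alpha+\beta+\gamma=0$. Put

$$M(b,b')=t(\alpha)t(\beta)t(\gamma)+t(-\alpha)t(-\beta)t(-\gamma).$$

Taking $b$ and $b'$ up to sign gives a $4\times4$ matrix $M$. Its entries are sections of $\mathcal O_\Theta(3\Theta)$, and they are **even** functions of $z$.

*Step 1: each column of $M$ solves $(E_{\mathcal S^+})$, and each row solves $(E_{\mathcal S^-})$.* We show that this is a formal consequence of $(E_{\mathcal V})$ with $d=1$. Those relations are invariant under signed permutations. So it suffices to check the equation centred at $\frac12(1,1,1,1)$ for the column $\frac12(1,1,1,-1)$.

Write $t_{ij}=t(e_i+e_j)$, $t_{i\bar j}=t(e_i-e_j)$, and so on. Let $\{i,j,k\}=\{1,2,3\}$. The entry of this column in the row $\frac12(e_i+e_j-e_k-e_4)$ is

$$t_{i\bar j}\,t_{j4}\,t_{\bar i\bar4}+t_{j\bar i}\,t_{i4}\,t_{\bar j\bar4},$$

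and in the equation it is multiplied by $t_{ij}t_{k4}$. Grouping the six resulting terms in pairs gives

$$\sum_{i=1}^3t_{\bar i\bar4}\,t_{j4}t_{k4}\,(t_{ij}t_{i\bar j}+t_{ik}t_{i\bar k})=-\sum_{i=1}^3t_{\bar i\bar4}\,t_{j4}t_{k4}\,t_{i4}t_{i\bar4}=-t_{14}t_{24}t_{34}\sum_{i=1}^3t_{i\bar4}t_{\bar i\bar4}=0.$$

We used $(E_{\mathcal V})$ first at $e_i$ and then at $-e_4$.

*Step 2: $M\neq0$.* Since $4a_i=2(a_i+a_j)+2(a_i-a_j)$, some root $\alpha$ has $2a(\alpha)\notin\Lambda$. Take an entry of $M$ whose hexagon contains $\alpha$. If it vanished, the prime divisor $Y_{a(\alpha)}$ would equal $Y_{-a(\alpha)}$, $Y_{-a(\beta)}$ or $Y_{-a(\gamma)}$. Then $2a(\alpha)$, $a(\gamma)$ or $a(\beta)$ would lie in $\Lambda$, which is false.

*Step 3: $M$ has rank one.* The hexagon of this nonzero entry has the form $\{b_i-b_j\}$ for three mutually orthogonal vectors $b_1,b_2,b_3\in\mathcal S^+$. In $(E_{\mathcal S^+})$, take the equations and unknowns indexed by $b_1,b_2,b_3$. The corresponding submatrix has zero diagonal. Its determinant is the nonzero entry of $M$ multiplied by $t(b_1+b_2)t(b_2+b_3)t(b_1+b_3)$. So the solution space of $(E_{\mathcal S^+})$ has dimension at most one over $\mathbb F$. By Step 1, $M$ has rank one.

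*Step 4: parity.* Divide a nonzero column of $M$ by the greatest common divisor of its entries, which is Cartier. This gives sections $d(b)$ of a line bundle $L$ on $\Theta$ with no common divisor. Since $M$ has rank one,

$$M(b,b')=d(b)\,d'(b')$$

for rational sections $d'(b')$ of $L'=L^{-1}(3\Theta)$. These have no poles, because the $d(b)$ have no common divisor.

Suppose that both $L$ and $L'$ have two independent sections. By Lemma 2(b), every entry of $M$ is then the product of some $\partial_U\theta$ and a section of $\mathcal O_\Theta(2\Theta)$. Such a product is **odd**. So $M=0$, contradicting Step 2.

Hence either $d$ or $d'$ is proportional to a nonzero constant vector. By Step 1 this vector solves the corresponding system. By (∗), none of its entries is zero. ∎

Replacing $a_4$ by $-a_4$ exchanges $\mathcal S^+$ and $\mathcal S^-$. So we assume from now on that $(E_{\mathcal S^-})$ has a constant solution $d$. Put

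$$\pi_1=\tfrac12(1,1,1,1),\quad\pi_2=\tfrac12(1,1,-1,-1),\quad\pi_3=\tfrac12(1,-1,1,-1),\quad\pi_4=\tfrac12(1,-1,-1,1),$$

and $p_i=a(\pi_i)$. Then (2) holds. Let $I=\{\pm1,\dots,\pm4\}$ and $p_{-i}=-p_i$. We have $p_i\pm p_j\notin\Lambda$ whenever $|i|\neq|j|$. Write $[\,\cdot\,,\cdot\,]$ for the determinant on $\mathbb F^2$.

**Proposition 4.** *There are vectors $s_i\in\mathbb F^2$, for $i\in I$, such that*

$$m_{ij}:=[s_i,s_j]\in\mathbb C^\times\cdot\theta(z+p_i+p_j)\qquad\text{whenever }|i|\ne|j|.$$

*Proof.* The sixteen vectors $\frac12\sum\delta_i\pi_i$, with $\delta\in\{\pm1\}^4$, make up $\mathcal V\cup\mathcal S^-$. Extend $d$ by $1$ on $\mathcal V$. It is then an even, nowhere zero function of $\delta$, so we can write

$$d(\delta)=\exp\Big(\mu+\mu'\delta_1\delta_2\delta_3\delta_4+\sum_{i<j}\mu_{ij}\delta_i\delta_j\Big).$$

It follows that

$$d(\delta)\,d(\delta_1,\delta_2,-\delta_3,-\delta_4)=e^{2\mu+2\mu'\delta_1\delta_2\delta_3\delta_4}\,e^{2\mu_{12}\delta_1\delta_2}\,e^{2\mu_{34}\delta_3\delta_4},$$

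and similarly for the other two pairings. Put $t'_{ij}=e^{2\mu_{ij}\delta_i\delta_j}\,t(\delta_i\pi_i+\delta_j\pi_j)$. The equation centred at $\delta$ becomes

$$t'_{12}t'_{34}+t'_{13}t'_{24}+t'_{14}t'_{23}=0 .$$

For $i<j$ define $m_{\delta_ii,\delta_jj}=t'_{ij}$, with the sign reversed when $(i,j)=(1,3)$, and extend antisymmetrically. The $m$'s then satisfy the Plücker relation on each of the sixteen quadruples $\{\delta_11,\dots,\delta_44\}$. So if five of the six equalities $[s_i,s_j]=m_{ij}$ hold in such a quadruple, the sixth holds too.

Choose $s_1,s_2$ with bracket $m_{12}$. Define $s_{\pm3}$ and $s_{\pm4}$ by their brackets with $s_1,s_2$. The quadruples $\{1,2,\pm3,\pm4\}$ give the brackets between them. Define $s_{-1}$ by its brackets with $s_2,s_3$, and use the quadruples $\{-1,2,3,\pm4\}$ and then $\{-1,2,-3,4\}$. Define $s_{-2}$ in the same way, with the roles of $1$ and $2$ exchanged. The quadruple $\{-1,-2,3,4\}$ gives the last bracket. ∎

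## 4. Construction of a curve

Let $\mathbb C_n=\mathbb C[\varepsilon]/(\varepsilon^n)$. For $x\in V\otimes\mathbb C_n$, let $H(x)$ be the module of $\mathbb C_n$-valued holomorphic functions on $\widetilde\Theta$ with the automorphy factors of $\theta(z+x)$. If $x\bmod\varepsilon$ is not in $\Lambda$, induction on $n$ gives $H(x)=\mathbb C_n\,\theta(z+x)$.

A *wave vector at $x$* is an element $\psi\in\mathbb F^2\otimes\mathbb C_n$ such that $[\psi,s_i]\in H(x+p_i)$ for all $i\in I$.

**Lemma 5.**

(a) *Each $s_l$ is a wave vector at $p_l$. If $\psi,\psi'$ are wave vectors at $x,y$, then $[\psi,\psi']\in H(x+y)$.*

(b) *Let $|i|,|j|,|k|$ be distinct, and let $\psi_l\in H(x+p_l)$ for $l=i,j,k$. There is a wave vector $\psi$ at $x$ with $[\psi,s_l]=\psi_l$ for $l=i,j,k$ if and only if*

$$\psi_im_{jk}+\psi_jm_{ki}+\psi_km_{ij}=0.\tag{3}$$

(c) *If $\psi,\psi'$ are nonzero wave vectors at $x,y\in V$ and $[\psi,\psi']=0$, then $x-y\in\Lambda$.*

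(d) *The wave vectors at a point $x\in V$ form a space of dimension at most one.*

*Proof.* Suppose that $\psi$ and $\psi'$ satisfy the defining condition for just three indices $i,j,k$ with distinct absolute values. The identity

$$[\psi,\psi']=\big([\psi,s_i][\psi',s_j]-[\psi,s_j][\psi',s_i]\big)/m_{ij}$$

shows that $[\psi,\psi']$ has the automorphy factors of $\theta(z+x+y)$, with poles only along $Y_{p_i+p_j}$. Likewise it has poles only along $Y_{p_i+p_k}$. These prime divisors are distinct and $\Theta$ is normal, so $[\psi,\psi']\in H(x+y)$.

Applied to $s_l$ and $s_{-l}$, this shows that $s_l$ is a wave vector, and (a) follows. For (b), equation (3) is the linear-algebra condition for a vector $\psi$ with the three given brackets to exist. The first paragraph, with $\psi'=s_l$, then shows that $\psi$ is a wave vector.

For (c), write $\psi'=h\psi$, where $h$ is a rational section of $\mathcal O_\Theta(\Theta_y-\Theta_x)$. At least two of the brackets $[\psi,s_i]$ with $i=1,2,3$ are nonzero. Their divisors are prime and have different classes, so $h$ has no poles. A numerically trivial bundle with a nonzero section is trivial, so $x-y\in\Lambda$.

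For (d), choose $i\in\{1,2\}$ with $x\pm p_i\notin\Lambda$. By (c), the map $\psi\mapsto[\psi,s_i]$ into the line $H(x+p_i)$ is injective. ∎

By (2) and the torsion hypothesis, some $2p_i$ is not in $\Lambda$. Proposition 4 is symmetric in the indices, so we may suppose $2p_1\notin\Lambda$. Lemma 5(a) and (c) then give

$$[s_1,s_{-1}]=\partial_U\theta\qquad\text{for some }U\neq0 .$$

**Proposition 6.** *For every $n\geq1$ there are a polynomial $w=\varepsilon U+O(\varepsilon^2)$ with coefficients in $V$ and a wave vector $\psi$ at $p_1+w$ over $\mathbb C_n$ with $\psi\equiv s_1\bmod\varepsilon$.*

*Proof.* For $n=1$ take $w=\varepsilon U$ and $\psi=s_1$. Suppose that $w$ and $\psi$ are given for some $n$. We first show that

$$[\psi,s_{-1}]=\lambda\,\theta(z+w+\varepsilon^nW)/\varepsilon\qquad\text{on }\widetilde\Theta\tag{4}$$

for some unit $\lambda\in\mathbb C_n$ and some $W\in V$. For $n=1$ this holds with $W=0$.

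For $n\geq2$ we use the following fact: *if $\partial_W\theta$ lifts to $H(\varepsilon U)$ over $\mathbb C_2$, then $W\in\mathbb CU$.* To see this, identify $V$ with $H^1(A,\mathcal O)$ by the polarization. The obstruction to lifting is $U\cup\partial_W\theta\in H^1(\Theta,\mathcal O(\Theta))$. The coboundary of the restriction sequence sends $\partial_W\theta$ to $\pm W$. So it sends the obstruction to $\pm U\wedge W\in H^2(A,\mathcal O)=\bigwedge^2V$.

Both $[\psi,s_{-1}]$ and $\varphi_0=\theta(z+w)/\varepsilon$ lie in $H(w)$ and reduce to $\partial_U\theta$. Suppose that $[\psi,s_{-1}]-\lambda\varphi_0$ is divisible by $\varepsilon^j$, where $1\le j\le n-1$. The quotient lies in $H(w)$ over $\mathbb C_{n-j}$ and reduces to some $\partial_W\theta$. If $j\le n-2$, then $W\in\mathbb CU$, and adjusting $\lambda$ increases $j$. When $j=n-1$, we obtain (4).

Put $x=p_1+w+\varepsilon^nW$. Multiply relation (3) for $\psi$ and the indices $-1,2,3$ by $\varepsilon$. This gives a relation over $\mathbb C_{n+1}$. By (4), it says that the function

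$$\begin{aligned}\Phi(z)={}&\lambda_1\,\theta(z+x-p_1)\,\theta(z+p_2+p_3)+\varepsilon\lambda_2\,\theta(z+x+p_2)\,\theta(z-p_1+p_3)\\&+\varepsilon\lambda_3\,\theta(z+x+p_3)\,\theta(z-p_1+p_2)\end{aligned}$$

vanishes on $\widetilde\Theta$. Here $\lambda_i\in\mathbb C_{n+1}$, and $\lambda_1$ is a unit. The quotient $\Phi/\theta$ is entire, and its automorphy factors force

$$\Phi(z)=\lambda_0\,\theta(z)\,\theta(z+x-p_1+p_2+p_3)\qquad\text{on }V$$

for some $\lambda_0\in\mathbb C_{n+1}$. Replace $z$ by $z+p_1-p_2$ and restrict to $\widetilde\Theta$ again:

$$\begin{aligned}&\lambda_1\,\theta(z+x-p_2)\,\theta(z+p_1+p_3)+\varepsilon\lambda_2\,\theta(z+x+p_1)\,\theta(z-p_2+p_3)\\&\qquad=\lambda_0\,\theta(z+x+p_3)\,\theta(z+p_1-p_2).\end{aligned}$$

This is a relation (3) for the indices $1,-2,3$. By Lemma 5(b) it defines a wave vector at $x$ over $\mathbb C_{n+1}$. Modulo $\varepsilon$, its bracket with $s_1$ is zero, and its bracket with $s_{-2}$ is a nonzero constant times $m_{1,-2}$. After scaling, it therefore reduces to $s_1$. ∎

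Consider the three functions

$$\theta(z+x+p_2)\,m_{34}(z),\qquad\theta(z+x+p_3)\,m_{42}(z),\qquad\theta(z+x+p_4)\,m_{23}(z).\tag{5}$$

Evaluate them at all triples of points $z\in\widetilde\Theta$ and take the $3\times3$ determinants. These functions of $x$ generate a $\Lambda$-invariant ideal, and so define a closed subscheme $T\subset A$.

For the wave vectors of Proposition 6, equation (3) is a linear relation among the functions (5) with unit coefficients. Since $U\ne0$, the scheme $T$ contains subschemes of every length supported at $p_1$. Hence **$T$ contains an irreducible curve $\Gamma$.**

## 5. The involution on the curve

Let $u:C\to\Gamma\subset A$ be the normalization. We also write $u:\widetilde C\to V$ for a lift to the universal cover, which is a disc.

At $u(x)$ the functions (5) satisfy a nontrivial linear relation, with coefficients meromorphic in $x\in\widetilde C$. By Lemma 5(b), this gives a meromorphic family of wave vectors $\psi(x)$ at $u(x)$. By Weierstrass' theorem we can multiply by a meromorphic function of $x$ so that the brackets with $s_2,s_3,s_4$ are holomorphic in $x$ and **$\psi(x)\neq0$ for every $x$**.

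Let $\varphi$ be any wave vector, at a point $p\in V$. By Lemma 5(a),

$$[\psi(x),\varphi]=\kappa(x)\,\theta(z+u(x)+p)\qquad\text{on }\widetilde\Theta,$$

where $\kappa$ is meromorphic, and holomorphic wherever $u(x)+p\notin\Lambda$. The right side makes sense for every $z\in V$. We denote it by $F_\varphi(x)$.

Suppose that $u(x')-u(x)=\ell+\tau\ell'\in\Lambda$. Lemma 5(d) gives $\psi(x')=h\,e^{-2\pi i\ell'\cdot z}\psi(x)$, for a nonzero constant $h=h(x,x')$. Therefore

$$F_\varphi(x')=h\,e^{-2\pi i\ell'\cdot z}\,F_\varphi(x)\qquad\text{for all }z\in V,\tag{6}$$

provided that $u(x)+p\notin\Lambda$. Indeed, both sides are constant multiples of $\theta(z+u(x')+p)$, and they agree on $\widetilde\Theta$. The factor in (6) does not depend on $\varphi$. For deck transformations, these factors define a line bundle $L_z$ on $C$, and every $F_\varphi$ is a meromorphic section of $L_z$.

Taking $\varphi=\psi(y)$ gives an antisymmetric meromorphic section of $L_z\boxtimes L_z$:

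$$G_z(x,y)=k(x,y)\,\theta(z+u(x)+u(y)).$$

Let $\Delta\subset C\times C$ be the diagonal. If $\Gamma=-\Gamma$, let $\sigma$ be the involution of $C$ with $u\circ\sigma=-u$, and let $\Delta_\sigma$ be its graph. Otherwise put $\Delta_\sigma=0$.

**Lemma 7.** *The divisor of $k$ is the pullback of $\Delta-\Delta_\sigma$.*

*Proof.* By (6), the divisor descends to $C\times C$. By Lemma 5(c), it is supported where $u(x)=\pm u(y)$ in $A$, hence on $\Delta\cup\Delta_\sigma$.

By antisymmetry $k$ vanishes on $\Delta$. If it vanished to order two, we would have $[\psi(x),\partial_x\psi(x)]=0$ for all $x$. The direction of $\psi(x)$ would then be independent of $x$, contradicting Lemma 5(c).

At a general point of $\Delta_\sigma$, and for general $z\in\widetilde\Theta$, the bracket $[\psi(x),\psi(y)]$ is nonzero. There $\theta(z+u(x)+u(y))$ has a simple zero, because $\partial_{u'(x)}\theta(z)\neq0$. So $k$ has a simple pole. ∎

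Let $u_*:JC\to A$ be induced by $u$. It is surjective because $A$ is simple. Its transpose with respect to the principal polarizations is $u^t(w)=u^*\mathcal O(\Theta-\Theta_w)$ [BL, §11.3]. Restricting $G_z$ to $C\times\{x\}$ gives

$$L_z\cong u^*\mathcal O(\Theta_{z+u(x)})\otimes\mathcal O_C(x-\sigma x),\tag{7}$$

where $\sigma x$ is omitted if $\Gamma\neq-\Gamma$. The left side does not depend on $x$.

If $\Gamma\neq-\Gamma$, then (7) gives $u^tu_*=1$, so $(A,\Theta)$ is the Jacobian of $C$. But on a Jacobian the divisor $Y_{u(x)-u(y)}$ is reducible, by Weil's classical theorem. This contradicts Lemma 2(a).

So $\Gamma=-\Gamma$, and (7) gives $u^tu_*=1-\sigma$. Then $u_*u^tu_*=2u_*$, and so $u_*u^t=2$. We have shown

$$u^tu_*=1-\sigma,\qquad(u^t)^*\Theta_C\equiv2\Theta,\tag{8}$$

where $\Theta_C$ is the theta divisor of $JC$ and $\equiv$ is numerical equivalence. In particular, $u^t$ is an isogeny from $A$ onto $P_C=(1-\sigma)JC$.

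## 6. The fixed points come in pairs

Let $R$ be the set of fixed points of $\sigma$, with $|R|=2n\geq0$. Its image $u(R)$ consists of $2$-torsion points. It remains to show that $u$ identifies the points of $R$ in pairs, and that all the $p_i$ lie over $\Gamma$. Both facts come from a residue pairing.

Fix a general $z\in V$, so that in particular $\theta(z)\neq0$. The leading coefficient of $G_z$ along $\Delta_\sigma\cong C$ is a section $\rho$ of $L_z\otimes\sigma^*L_z\otimes K_C^{-1}$. The curves $\Delta$ and $\Delta_\sigma$ meet transversally, so $\rho$ has divisor $R$. The antisymmetry of $G_z$ shows that $\rho$ is $\sigma$-invariant.

For meromorphic sections $F,F'$ of $L_z$ that are regular on $R$, define a $1$-form and a pairing by

$$\omega(F,F')=F\cdot\sigma^*F'/\rho,\qquad B(F,F')=\sum_{r\in R}\operatorname{Res}_r\omega(F,F').$$

Then $\sigma^*\omega(F,F')=\omega(F',F)$.

For general $x$, put $F_x=G_z(\cdot,x)$. Its only pole is a simple pole at $\sigma x$. By the definition of $\rho$, if $F'$ is regular at $x$ then

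$$\operatorname{Res}_{\sigma x}\omega(F_x,F')=F'(x).\tag{9}$$

Outside $R$, the form $\omega(F_x,F_{x'})$ has poles only at $\sigma x$ and $x'$. Its residues there are $G_z(x,x')$ and $G_z(x',x)$, which cancel. The residue theorem gives

$$B(F_x,F_{x'})=0.\tag{10}$$

Let $D=x_1+\dots+x_d$ be a general effective divisor of odd degree. By (7) and (8), $L_z$ has a meromorphic section $F_D$, unique up to a scalar, with divisor

$$u^*\Theta_{z+u(D)}+D-\sigma D .$$

**Lemma 8.** *$F_D$ is a linear combination of $F_{x_1},\dots,F_{x_d}$.*

*Proof.* We prove this for every $z$ with $\theta(z)\ne0$. The case $d=1$ is trivial. For $d=3$, consider the Pfaffian

$$\Pi(y)=G_z(y,x_1)G_z(x_2,x_3)+G_z(y,x_2)G_z(x_3,x_1)+G_z(y,x_3)G_z(x_1,x_2).$$

As a function of $z$ it vanishes on $\widetilde\Theta$, by the Plücker relation for the vectors $\psi(y),\psi(x_1),\psi(x_2),\psi(x_3)$. Its automorphy factors then give

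$$\Pi(y)=\mu(y)\,\theta(z)\,\theta(z+u(y)+u(D)),$$

where $\mu$ is independent of $z$ and holomorphic away from $\sigma D$. As a section of $L_z$, the Pfaffian has simple poles on $\sigma D$ and vanishes on $D$. For general $D$, the last theta factor is nonzero at these six points. Hence $\operatorname{div}\Pi\geq\operatorname{div}F_D$, and $\Pi$ is a nonzero multiple of $F_D$.

For $d>3$, write $D=D'+x_1+x_2+x_3$. Apply the case $d=3$ at $z+u(D')$, and use the isomorphism $L_z\cong L_{z+u(D')}(D'-\sigma D')$. This puts $F_D$ in the span of the three sections $F_{D'+x_j}$. Induction finishes the proof. ∎

Let $\mathcal W$ be the span of the sections $F_x$ for general $x$, together with the sections $F_{s_i}$ for which $p_i$ does not lie over $\Gamma$. For each $\eta\in u(R)$, choose a preimage $r_\eta\in R$ and trivialize $L_z$ there. By (6), the value of any $F\in\mathcal W$ at another preimage of $\eta$ is a fixed multiple of $F(r_\eta)$. So there are constants $\beta_\eta$ such that

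$$B(F,F')=\sum_{\eta\in u(R)}\beta_\eta\,F(r_\eta)F'(r_\eta)\qquad\text{for }F,F'\in\mathcal W .$$

If $\eta$ has only one preimage in $R$, then $\beta_\eta\neq0$.

**Lemma 9.** *Every $\beta_\eta$ is zero.*

*Proof.* Take $D$ general of large odd degree. Then $w=z+u(D)$ is a general point of $A$. The form $\omega(F_D,F_D)$ has divisor $u^*(\Theta_w+\Theta_{-w})-R$. Fix an isomorphism $u^*\mathcal O(2\Theta)\cong K_C(R)$. After scaling $F_D$, this form corresponds to $\theta(u+w)\theta(u-w)$. Taking residues gives

$$F_D(r_\eta)^2=\kappa_\eta\,\theta(w+\eta)\,\theta(w-\eta),$$

where $\eta$ is lifted to $V$ and $\kappa_\eta\ne0$ does not depend on $D$.

Fix $\eta_0\in u(R)$ and put

$$\phi_\eta(w)=\frac{\theta(w+\eta)\theta(w-\eta)}{\theta(w+\eta_0)\theta(w-\eta_0)}\in\mathbb C(A).$$

The divisor of $\phi_\eta$ is $2\Theta_\eta-2\Theta_{\eta_0}$. For $\eta\neq\eta_0$, the divisor $\Theta_\eta-\Theta_{\eta_0}$ is not principal, so $\phi_\eta$ is not a square.

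Fix a general $x$, so that $F_x(r_\eta)\ne0$ for all $\eta$. By (10) and Lemma 8, $B(F_x,F_D)=0$. So for general $w$, some choice of signs gives

$$\sum_\eta\pm\,\beta_\eta\,F_x(r_\eta)\sqrt{\kappa_\eta}\,\sqrt{\phi_\eta(w)}=0 .$$

The product of these expressions over all choices of signs is a rational function, and it vanishes identically. So one of the expressions vanishes in the field obtained from $\mathbb C(A)$ by adjoining all the $\sqrt{\phi_\eta}$. Taking the trace to $\mathbb C(A)$ kills every term with $\eta\neq\eta_0$. Hence $\beta_{\eta_0}=0$. ∎

### Proof of the Theorem

Suppose that some $p_i$ does not lie over $\Gamma$. Then $F=F_{s_i}$ is a holomorphic section of $L_z$, and it is nonzero by Lemma 5(c). By (9), the residue theorem and Lemma 9, we have $F(x)=-B(F_x,F)=0$ for general $x$. This is a contradiction. So all the $p_i$ lie over $\Gamma$.

Suppose next that $n\geq1$, and let $\nu=|u(R)|$. By Lemma 9, each point of $u(R)$ has at least two preimages in $R$, so $\nu\le n$.

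Let $g'$ be the genus of $C/\sigma$. Then $g=\dim P_C=g'+n-1$ and $\chi(\Theta_C|_{P_C})=2^{g'}$ [Mu, §3]. By (8),

$$|\ker u^t|=2^{g-g'}=2^{n-1}.$$

On the other hand, $\ker u^t=u_*\ker(1-\sigma)$. Every $\sigma$-invariant divisor class contains an invariant divisor, by Hilbert's Theorem 90. Such a divisor is a combination of divisors $x+\sigma x$ and points of $R$. So $\ker u^t$ is generated by differences of points of $u(R)$, and its order is at most $2^{\nu-1}$. Therefore $\nu=n$, and $u$ identifies the points of $R$ exactly in pairs.

Let $X$ be obtained from $C$ by gluing these pairs, with $X=C$ if $n=0$. Then $(X,\sigma)$ is a Beauville pair, and its Prym variety $(P,\Xi)$ maps isogenously onto $P_C$.

The map $u$ factors through $X$, so $u^t$ lifts to a homomorphism $A\to\operatorname{Pic}^0X$. Its image is connected and anti-invariant under $\sigma$, so it gives an isogeny $A\to P$. By (8), this isogeny pulls $\Xi$ back to $\Theta$. Both polarizations are principal, so it is an isomorphism of ppavs.

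This isomorphism sends $u(x)-u(y)$ to $[x-\sigma x-y+\sigma y]$. Indeed, by (8) the two agree after applying the isogeny $P\to P_C$, and they agree when $x=y$. So $u$ is the Abel–Prym map. Since the $p_i$ lie over $u(C)$ and (2) holds, the given quadrisecant is a Fay quadrisecant. ∎

## 7. Proofs of the corollaries

*Corollary 1.* The "if" direction is the Theorem. Conversely, by [Be, §§5–6], a point of $\overline{\mathcal P}_g$ is a product of Jacobians and of Prym varieties of Beauville pairs, where now the curves may be reducible. After rational components are contracted, the Prym of a reducible curve is isogenous to a nontrivial product. Jacobians have $\dim\operatorname{Sing}\Theta\geq g-4$. So our simple ppav is the Prym variety of an irreducible Beauville pair. A general Fay quadrisecant of this pair is not contained in $A[4]$. ∎

*Corollary 2.* If $\dim\operatorname{Sing}\Theta\geq g-4$, there is nothing to prove. Otherwise the Theorem puts $A$ in $\overline{\mathcal P}_g$. Pryms of étale covers have $\dim\operatorname{Sing}\Theta\geq g-6$ [Ber], and this condition is closed in $\mathcal A_g$. ∎
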